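\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bj}{\mathbf j}
\newcommand{\fc}{\mathfrak c}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Quasiperiodic water waves beyond the cubic time scale]{Spatially quasiperiodic gravity water waves beyond the cubic time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
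We prove that two-dimensional deep water gravity waves with quasiperiodic data of size $\e$ exist up to time $T\e^{-2}$, for every $T$, as soon as $\e\le\e_0(T)$. The threshold does not depend on the basic wave numbers, so the result covers the fully developed Benjamin--Feir instability. For Diophantine wave numbers the lifespan is at least $c\,\e^{-2}\log(1/\e)$. On the time scale $\e^{-2}$ the solutions resolve into wave trains whose envelopes solve the focusing cubic Schr\"odinger equation. A main step is to show that this equation is globally well-posed for smooth quasiperiodic data of any size and with any frequencies, and that the amplitude of its solutions grows at most linearly in time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the long time behavior of two-dimensional gravity waves on deep water whose initial profile is quasiperiodic in space. Ifrim, Wilkening and Zhao \cite{IWZ} recently showed that this Cauchy problem is locally well-posed. Their work is motivated by the Benjamin--Feir instability, rogue waves and Fermi--Pasta--Ulam recurrence among waves of incommensurate lengths. These phenomena lie outside a local theory. For waves of amplitude $\e$ they unfold over many multiples of the cubic time scale $\e^{-2}$.

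We prove that small quasiperiodic waves exist for any multiple of this time, uniformly in the basic wave numbers, and we describe their evolution. This is not a perturbative statement. When two wave numbers differ by $O(\e)$, the motion on the cubic time scale is governed by the focusing nonlinear Schr\"odinger equation (NLS) with quasiperiodic data of size one. The conservation laws of that equation control only averages over the line, and these do not bound the amplitude. We therefore also have to solve the global Cauchy problem for the focusing NLS with large quasiperiodic data.

\subsection{Prior work}
The quasiperiodic initial value problem was formulated and studied numerically by Wilkening and Zhao \cite{WZ}. The local theory is in \cite{IWZ}; see also \cite{ABZ} for uniformly local data. With surface tension, quasiperiodic traveling waves were constructed in \cite{QPT}. We know of no earlier long time result for general quasiperiodic data.

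For decaying or periodic data, cubic energy estimates go back to Wu \cite{Wu09} and to Hunter, Ifrim and Tataru \cite{HIT}. We use the normal form and the modified energy method of \cite{HIT}. Dyachenko and Zakharov \cite{DZ} discovered that the nontrivial four-wave resonances have vanishing coefficients; see also \cite{CW}. This leads to the lifespan $\e^{-3}$ on a fixed circle \cite{BFP} and on the line \cite{Wu20}, and to results for random data on long circles \cite{DIP}. The NLS approximation has been justified for decaying envelopes \cite{TW,IT}, and for envelopes that are periodic or periodic plus decaying \cite{CS,Su}.

For the NLS with quasiperiodic, almost periodic or bounded data, local solutions were obtained in \cite{Oh1,DSS,DLX}, and the global problem is discussed in \cite{DSS}. Global solutions are known for special classes of such data, for instance finite gap data and, in the defocusing case, those of \cite{BE,Oh2}. For the KdV equation there are global results for small analytic quasiperiodic data \cite{DG} and for smooth ergodic data \cite{Ko}. The latter rests on the Weyl functions of a self-adjoint Lax operator, whereas the focusing Lax operator is not self-adjoint. Our argument combines Weyl functions, as in \cite{Ko}, with entire solutions of the Lax pair, as in \cite{BM}. It also exploits the unitarity that underlies Zhou's vanishing lemma \cite{Zh}.

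\subsection{Water waves in holomorphic coordinates}
We use the formulation of \cite{HIT,IWZ}, with gravity equal to one. The free surface is $\alpha\mapsto\alpha+W(t,\alpha)$, and $Q$ is the trace of the complex velocity potential. The equations are
\begin{equation}\label{ww}
\left\{\begin{aligned}
&W_t+F(1+W_\alpha)=0,\\
&Q_t+FQ_\alpha-iW+P\big[|Q_\alpha|^2/J\big]=0,
\end{aligned}\right.
\qquad F=P\Big[\frac{Q_\alpha-\bar Q_\alpha}{J}\Big],\quad J=|1+W_\alpha|^2 .
\end{equation}
The multiplier $P$ has symbol $1,\frac12,0$ at negative, zero and positive frequencies, and $\bar P=I-P$. Set
\begin{gather*}
R=\frac{Q_\alpha}{1+W_\alpha},\qquad Y=\frac{W_\alpha}{1+W_\alpha},\qquad h=2\Re W,\\
b=2\Re\big(R-P[R\bar Y]\big),\qquad a=2\Im P[R\bar R_\alpha],\qquad M=2\Re P[R\bar Y_\alpha-Y\bar R_\alpha].
\end{gather*}
With $D_t=\partial_t+b\partial_\alpha$, the system \eqref{ww} implies the polynomial equations
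\begin{equation}\label{wwd}
D_tY+|1-Y|^2R_\alpha=(1-Y)M,\qquad D_tR=i(1+a)Y-ia,\qquad D_th=2\Re R-2b .
\end{equation}
The first two form the differentiated system of \cite{HIT,IWZ}.

\subsection{The set-up for quasiperiodic solutions}
Call $k\in\R^d$ \emph{admissible} if its entries are rationally independent and $\max|k_i|\le1$. The second condition only fixes the scaling. A quasiperiodic function is the restriction of a function of $\theta\in\T^d$ to the line $\theta=k\alpha$. We work on $\T^d$, with normalized measure, and write
\[
\partial_\alpha=\la k,\nabla_\theta\ra,\qquad D=-i\partial_\alpha,\qquad \xi_j=\la k,j\ra\quad(j\in\Z^d).
\]
A function is \emph{holomorphic} if it contains only harmonics $e^{-i\la j,\theta\ra}$ with $\xi_j>0$. The means of $W$ and $Q$ do not affect the other harmonics. We discard them, so that $W,Q,Y,R$ are holomorphic and \eqref{ww} is understood modulo constants. The mean of $F(1+W_\alpha)$ is imaginary, so \eqref{wwd} holds exactly.

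\subsection{Function spaces and control parameters}
Let $H^{s,\sigma}$ have the norm $\|\la D\ra^\sigma f\|_{H^s(\T^d)}$. Throughout we fix integers
\[
r=\lfloor d/2\rfloor+11,\qquad s\ge2r .
\]
We have not tried to optimize them. Our two control parameters are
\[
A=\|(W,|D|^{-\frac12}R)\|_{H^r\times H^r},\qquad
B=\|(W,R)\|_{\X^s}:=\|(W,|D|^{-\frac12}R)\|_{H^{s,1}\times H^{s,1}} .
\]
Both are conserved by the linear flow. The norm $B$ controls the norm of $(W_\alpha,R)$ in the space $\mathcal H^s=H^s\times H^{s,\frac12}$ of \cite{IWZ}. It also controls the amplitude of the long waves.

We use the following results of \cite{IWZ}, for fixed $k$. The system for $(W_\alpha,R)$ is locally well-posed in $\mathcal H^s$ for $s>\frac{d+1}2$. As long as the $\mathcal H^s$ norm remains small, solutions can be continued, smooth solutions remain smooth, and differences of solutions satisfy a Lipschitz bound in $\mathcal H^0$. One recovers $W$ and $Q$ by integrating \eqref{ww} in time.

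\subsection{The main results}
The equations are reversible, so we consider only $t\ge0$.

\begin{theorem}\label{t:life}
\textup{(a)} For every $T>0$ there are $\e_0>0$ and $C(T)$, depending only on $T,d,s$, with the following property. If $k$ is admissible and $\|(W,R)(0)\|_{\X^s}\le\e\le\e_0$, then the solution exists on $[0,T\e^{-2}]$ and satisfies there
\[
\|(W,R)(t)\|_{\X^s}\le C(T)\,\e .
\]

\textup{(b)} Suppose also that $|\xi_j|\ge\gamma|j|^{-\mu}$ for some $\gamma,\mu>0$ and all $j\ne0$. Then there is $c>0$ such that, for $\e$ small depending on $\gamma$ and $\mu$, the solution exists and satisfies $A\le2\e$ on $[0,c\,\e^{-2}\log(1/\e)]$.
\end{theorem}

The next result describes these solutions. The envelope of a wave train with time frequency $\om\neq0$ will solve
\begin{equation}\label{nlsom}
iu_\tau+\frac1{8\om^3}\partial_X^2u+\frac{\om^5}2|u|^2u=0\quad\text{on }\T^d,\qquad \partial_X=\la\lambda,\nabla_\theta\ra ,
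\end{equation}
for some $\lambda\in\R^d$.

\begin{theorem}\label{t:dyn}
Let $\e_n\to0$, let $k_n$ be admissible, and let $(W_n,R_n)$ be solutions with data of size $O(\e_n)$ in $\X^s$.Along a subsequence, there exist $\lambda\in\R^d$ and an at most countable family, indexed by $\fc$, of
\begin{itemize}
\item carriers $j_\fc\in\Z^d$, with frequencies $\om^n_\fc=\pm\la k_n,j_\fc\ra^{1/2}\to\om_\fc\ne0$,
\item global solutions $u_\fc$ of \eqref{nlsom} with $\om=\om_\fc$,
\item real phases $\varphi_\fc(\tau,\theta)$ with $\partial_X\varphi_\fc=0$,
\end{itemize}
such that for every $T$, in $H^r$ and uniformly for $0\le t\le T\e_n^{-2}$,
\[
W_n=W_n^{\mathrm{long}}+\e_n\sum_\fc e^{i\om_\fc^nt-i\la j_\fc,\theta\ra}\,\big(e^{i\varphi_\fc}u_\fc\big)\Big(\e_n^2t,\ \theta-\frac{k_nt}{2\om^n_\fc}\Big)+o(\e_n).
\]
The sum runs over the carriers with $\la k_n,j_\fc\ra>0$. The term $W_n^{\mathrm{long}}$ is the linear evolution of those harmonics of the data for which $\la k_n,j\ra\to0$.
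\end{theorem}

The phases are given explicitly by the data; see \eqref{V} below. Thus different wave trains interact only through phase shifts. Theorems \ref{t:life}(a) and \ref{t:dyn} depend on the following large data result.

\begin{theorem}\label{t:nls}
\textup{(a)} Every solution $u\in C([0,t_*];C_b^9(\R))$ of
\begin{equation}\label{nls}
iu_t+u_{xx}+2|u|^2u=0
\end{equation}
satisfies $\|u(t)\|_{L^\infty}\le C(1+t)$, where $C$ depends only on $\|u(0)\|_{C^7_b}$.

\textup{(b)} For every $\lambda\in\R^d$, every $\om\ne0$ and every integer $m>\frac d2+9$, equation \eqref{nlsom} is globally well-posed in $H^m(\T^d)$.
\end{theorem}

For a single modulated wave train the conclusion reads as follows.

\begin{corollary}\label{c:one}
Let $d\ge2$, let $k_\e=(1,\e\lambda_\e)$ be admissible with $\lambda_\e\to\lambda\in\R^{d-1}$, and let $u_0\in H^{s+1}(\T^{d-1})$. Let $u$ be the global solution of \eqref{nlsom} on $\T^{d-1}$ with $\om=1$ and data $u_0$. Take
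\[
W(0)=\e P\big[e^{-i\theta_1}u_0(\theta_2,\dots,\theta_d)\big],\qquad R(0)=-i|D|^{\frac12}W(0).
\]
Then for every $T$, uniformly in $\alpha\in\R$ and $0\le t\le T\e^{-2}$,
\[
W(t,k_\e\alpha)=\e\,e^{i(t-\alpha)}\,u\big(\e^2t,\ \e\lambda_\e(\alpha-t/2)\big)+o(\e).
\]
Moreover, the constant in Theorem \ref{t:life}(a) must satisfy $C(T)\ge ce^{cT}$ for some $c>0$.
\end{corollary}

So every recurrence cycle and every rogue wave of a smooth quasiperiodic NLS solution, however late it occurs, is reproduced by water waves. The last assertion shows that the $O(\e)$ bound up to time $\e^{-3}$ of \cite{BFP} has no quasiperiodic analogue that is uniform in $k$. Our proof of Theorem \ref{t:life}(a) uses compactness, and gives no rate for $\e_0(T)$.

\subsection{Outline of the proof}
Section \ref{s:nf} removes the quadratic terms and computes the cubic interactions. Section \ref{s:ee} shows that $B$ grows at a rate of at most $A^2$, uniformly in $k$; the product estimates it needs are collected in Section \ref{s:mult}. It then remains to control $A$. Section \ref{s:nls} proves Theorem \ref{t:nls} and can be read on its own. In Section \ref{s:lim} we find all possible limits of the rescaled dynamics and show that they are global. Section \ref{s:end} deduces the main results.

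\section{The normal form and the cubic interactions}\label{s:nf}

Put $S=\bar Q_\alpha W_\alpha-Q_\alpha\bar W_\alpha$. Then $F=R+P[S/J]$, and \eqref{ww} becomes
\begin{equation}\label{ww2}
\begin{aligned}
W_t+Q_\alpha&=-(1+W_\alpha)P[S/J],\\
Q_t-iW&=-(1-Y)Q_\alpha^2-Q_\alpha P[S/J]-P[|Q_\alpha|^2/J].
\end{aligned}
\end{equation}
Following \cite{HIT}, define, modulo constants,
\[
\tilde W=W-P[hW_\alpha],\qquad \tilde Q=Q-P[hQ_\alpha].
\]

\begin{lemma}\label{l:nf}
We have $\tilde W_t+\tilde Q_\alpha=G+G_4$ and $\tilde Q_t-i\tilde W=K+K_4$, where
\begin{align*}
G&=\partial_\alpha P[h\,PS],\\
K&=P\Big[Q_\alpha^2W_\alpha+h_\alpha|Q_\alpha|^2-Q_\alpha\bar PS+h\,\partial_\alpha\big(Q_\alpha^2+P|Q_\alpha|^2\big)\Big].
\end{align*}
The remainders $G_4,K_4$ are finite sums of expressions of degree at least four. They are built by products, conjugation and $P$ from $h,W_\alpha,Q_\alpha,Y$ and their first $\alpha$ derivatives.
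\end{lemma}

\begin{proof}
We expand \eqref{ww2} using $1/J=|1-Y|^2$ and $Y=W_\alpha-YW_\alpha$. The quadratic terms on the right are $-PS$ and $-Q_\alpha^2-P|Q_\alpha|^2$. The cubic terms are
\[
P[h_\alpha S]-W_\alpha PS,\qquad Q_\alpha^2W_\alpha-Q_\alpha PS+P[h_\alpha|Q_\alpha|^2].
\]
Along the linear flow, the two corrections contribute $PS$ and $Q_\alpha^2+P|Q_\alpha|^2$, which cancel the quadratic terms. Since $S$ is imaginary, the quadratic part of $h_t$ is $\bar PS-PS$. The cubic contributions of the corrections are therefore
\[
P\big[(PS-\bar PS)W_\alpha+h\,\partial_\alpha PS\big],\qquad
P\big[(PS-\bar PS)Q_\alpha+h\,\partial_\alpha(Q_\alpha^2+P|Q_\alpha|^2)\big].
\]
Adding these and using $P[\bar W_\alpha\bar PS]=0$ gives the result.
\end{proof}

A \emph{mode} is a pair $\bj=(j,\pm)$ with $\xi_j>0$. Its frequency is $\om_\bj=\pm\xi_j^{1/2}$. Define amplitudes $w_\bj$ by
\[
W=\sum_\bj w_\bj e^{-i\la j,\theta\ra},\qquad R=-i\sum_\bj\om_\bj w_\bj e^{-i\la j,\theta\ra},
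\]
so that $A^2=2\|w\|_{\ell^2_r}^2:=2\sum\la j\ra^{2r}|w_\bj|^2$. Define $\tilde w_\bj$ in the same way from $(\tilde W,\tilde Q_\alpha)$.

Suppose that $B$ is small. By Lemma \ref{l:nf} and \eqref{QR} below, we have $\tilde w_\bj=w_\bj+O(B^2)$ and, writing $\om=\om_\bj$ and $w_i=w_{\bj_i}$,
\begin{multline}\label{modes}
(\partial_t-i\om)\tilde w_\bj=\sum_{j_1+j_2+j_3=j}N_1\,w_1w_2w_3+\sum_{j_1+j_2-j_3=j}N_2\,w_1w_2\bar w_3\\
+\sum_{j_1-j_2-j_3=j}N_3\,w_1\bar w_2\bar w_3+O(B^4).
\end{multline}
The errors are uniform in $k$ and $\bj$. The $N_i$ are the symbols of $\frac12(G+\om K)$, symmetrized in the factors of the same type. The corresponding frequency mismatches are
\[
\Delta_1=\om_1+\om_2+\om_3-\om,\quad \Delta_2=\om_1+\om_2-\om_3-\om,\quad \Delta_3=\om_1-\om_2-\om_3-\om .
\]
The next lemma recovers the cancellation of \cite{DZ} and the frequency shift of \cite{LP}. We need them in a form that allows frequencies to merge or to tend to zero.

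\begin{lemma}\label{l:sym}
The symbols $N_i$ are imaginary and are $O(\max_l|\om_l|^5)$. We have
\begin{gather}
N_1=\tfrac i{12}\om^3(\om_1+\om_2+\om_3+\om)\Delta_1,\qquad N_3=\tfrac i4\om^2\om_1(\om_1+\om)\Delta_3,\label{null}\\
\Delta_2\cdot(\om_1+\om_2-\om_3+\om)=2(\om_1-\om_3)(\om_2-\om_3).\label{factor}
\end{gather}
Consider a sequence of interactions of the second type whose frequencies converge, with $\Delta_2\to0$. Then the limiting frequencies satisfy $\{\om_1,\om_2\}=\{\om,\om_3\}$, and
\begin{equation}\label{m}
N_2\to\tfrac i2\,m(\om,\om_3),\qquad m(\om,\om'):=\om^2\om'\min(\om^2,\om'^2).
\end{equation}
\end{lemma}

\begin{proof}
The factors $W_\alpha$ and $Q_\alpha$ have symbols $-i\om_l^2$ and $-i\om_l$. On a pair $w_2\bar w_3$, the expressions $|Q_\alpha|^2$ and $S$ have symbols $\om_2\om_3$ and $\om_2\om_3(\om_2-\om_3)$.

For the first type, $\om^2=\om_1^2+\om_2^2+\om_3^2$, and the relevant part of $(G,K)$ is $(0,\partial_\alpha(WQ_\alpha^2))$. Hence $N_1=\frac i6\om^3(\om_1\om_2+\om_2\om_3+\om_3\om_1)$, which is the stated formula.

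For the third type, $\om_1^2=\om^2+\om_2^2+\om_3^2$, so each inner projection $P$ acts as the identity. The relevant part of $(G,K)$ is $\partial_\alpha(\bar WS,\bar W|Q_\alpha|^2)$. Hence
\[
N_3=-\tfrac i4\om^2\om_1\big[(\om_2+\om_3)(\om_1+\om)-\om_2^2-\om_3^2\big],
\]
and we substitute $\om_2^2+\om_3^2=\om_1^2-\om^2$.

For the second type, $\om^2=\om_1^2+\om_2^2-\om_3^2$. This gives \eqref{factor}, and with it the claim about the limiting frequencies. We have $2N_2=n(\om_1,\om_2,\om_3)+n(\om_2,\om_1,\om_3)$, where
\begin{multline*}
n(\om_1,\om_2,\om_3)=\frac{i\om}2\Big[\om_1\om_2(\om_1^2+\om_2^2)-\om_1^2\om_2\om_3\\
+\om_2\om_3(\om_2-\om_3)\big(\om_1-p\,(\om+\om_1+\om_2+\om_3)\big)\Big]
\end{multline*}
and $p=1,\frac12,0$ according as $\om_2^2-\om_3^2$ is positive, zero or negative. If $\om_1\to\om$ and $\om_2,\om_3\to\om'$, the two terms of $2N_2$ tend to
\[
\tfrac i2\om^2\om'(\om^2-\om\om'+\om'^2)\quad\text{and}\quad
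\tfrac i2\om^2\om'\big(\om^2+\om\om'-\om'^2-2(\om^2-\om'^2)_+\big).
\]
The jumps of $p$ do not matter, since in the limit $p$ multiplies a quantity that vanishes at them. The sum is $i\,m(\om,\om')$.
\end{proof}

\section{Cubic energy estimates}\label{s:ee}

In this section and the next, implicit constants depend only on $d$ and $s$.

\begin{theorem}\label{t:ee}
There is a functional $E(W,R)$ such that every smooth solution with $A$ sufficiently small satisfies
\begin{enumerate}
\item Coercivity: $E\approx B^2$;
\item Growth bound: $\big|\frac d{dt}E\big|\lesssim A^2B^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\nu$ be a multi-index on $\T^d$ with $|\nu|\le s$, and write $U_\nu=(y,\rho)=\partial^\nu(Y,R)$. Put $g=|1-Y|^2$. Differentiating \eqref{wwd} gives
\begin{equation}\label{diffd}
D_ty+g\rho_\alpha=f_1,\qquad D_t\rho-i(1+a)y=f_2,\qquad \|f_1\|_{L^2}+\|f_2\|_{H^{0,\frac12}}\lesssim AB .
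\end{equation}
Indeed, with $\beta+\gamma=\nu$ and $\beta\neq0$, the terms of $f_1$ are $\partial^\beta b\,\partial^\gamma Y_\alpha$, $\partial^\beta g\,\partial^\gamma R_\alpha$ and $\partial^\nu((1-Y)M)$. Those of $f_2$ are $\partial^\beta b\,\partial^\gamma R_\alpha$, $\partial^\beta a\,\partial^\gamma Y$ and $\partial^\nu a$. All are covered by Lemmas \ref{l:prod} and \ref{l:table}.

\medskip
\emph{a) The modified energy.} For a real weight $f$ let
\[
\cE_f(U,U')=\Re\int f\big[(1+a)\bar yy'-ig\bar\rho_\alpha\rho'\big]\,d\theta .
\]
For $Z\in\{Y,R\}$ let
\[
L_\nu Z=\sum_{|\beta|\ge2}\binom\nu\beta\partial^\beta h\,\partial^{\nu-\beta}Z_\alpha+\sum_{\beta\ne0}\binom\nu\beta P\big[\partial^{\nu-\beta}Z\,\partial^\beta\bar Y\big].
\]
We define
\begin{multline*}
E_\nu=\cE_1(U_\nu,U_\nu)-2\sum_{l=1}^d\nu_l\,\cE_{\partial_lh}(U_\nu,\partial_\alpha U_{\nu-e_l})\\
-\int\Im Y_\alpha\,|\rho|^2\,d\theta-2\Re\int\big(\bar y\,L_\nu Y-i\bar\rho_\alpha L_\nu R\big)\,d\theta .
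\end{multline*}
We claim that, as a power series in $(W,Q)$, it agrees up to quartic terms with
\begin{equation}\label{enf}
\|\partial^\nu\tilde W_\alpha\|_{L^2}^2+\||D|^{\frac12}\partial^\nu\tilde Q_\alpha\|_{L^2}^2 .
\end{equation}
Up to cubic terms, $\tilde W_\alpha=Y-P[hY_\alpha+Y\bar Y]$ and $\tilde Q_\alpha=R-P[hR_\alpha+R\bar Y]$. Also $\||D|^{1/2}\rho\|_{L^2}^2=\int-i\bar\rho_\alpha\rho$ for holomorphic $\rho$. Expand \eqref{enf} by the Leibniz rule. The cubic terms with no derivative on $h$ or $\bar Y$ are
\begin{align*}
-2\Re\int\bar y(hy_\alpha+\bar Yy)&=\int(h_\alpha-2\Re Y)|y|^2,\\
2\Re\int i\bar\rho_\alpha(h\rho_\alpha+\bar Y\rho)&=-2\int\Re Y\,\Re(-i\bar\rho_\alpha\rho)-\int\Im Y_\alpha|\rho|^2 .
\end{align*}
The first line is in fact quartic. The first term on the right of the second line is the cubic part of $\cE_1(U_\nu,U_\nu)$. The terms with one derivative on $h$ give the sum over $l$, and the remaining terms give $L_\nu$. This proves the claim. By Lemma \ref{l:nf}, the power series of $\frac d{dt}E_\nu$ therefore starts at degree four.

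\medskip
\emph{b) There is no loss of derivatives.} For the moment regard $h,Y,R$ as independent unknowns obeying \eqref{wwd}. We write $\|f\|_{[m]}=\sum\la j\ra^m|\hat f_j|$. The \emph{high} norms of $h,Y,R$ are those of $H^{s,1}$, $H^s$, $H^{s,\frac12}$, and their \emph{low} norms are $\|h\|_{[10]}$, $\|Y\|_{[9]}$, $\|R\|_{[9]}$. Call a multilinear form in these functions and their conjugates \emph{tame} if it is bounded by a sum of products with two arguments in the high norms and the rest in the low norms. A tame form of degree $n$ is $O(A^{n-2}B^2)$.

We show that $\frac d{dt}E_\nu$ is a finite sum of tame forms of degree at least three. The estimates used below, including \eqref{diffd}, all come from the bilinear Lemma \ref{l:prod}, so they hold term by term in this multilinear sense.

Let $U,U'$ both satisfy \eqref{diffd}. This includes $\partial_\alpha U_{\nu-e_l}$, which is a combination of the $U_{\nu'}$ with $|\nu'|=|\nu|$. We use the identities
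\begin{equation}\label{transport}
\frac d{dt}\int\phi=\int(D_t+b_\alpha)\phi,\qquad \frac d{dt}\int\bar\rho_\alpha\phi=\int\big(\bar\rho_\alpha D_t\phi-D_t\bar\rho\;\phi_\alpha\big).
\end{equation}
The unbounded terms, which contain $\bar\rho_\alpha y'$ or $\bar y\rho'_\alpha$, cancel in pairs. What remains is
\begin{align*}
\frac d{dt}\cE_f(U,U')=\Re\int\Big\{&\bar yy'(D_t+b_\alpha)\big(f(1+a)\big)+(1+a)(fg)_\alpha\bar y\rho'-iD_t(fg)\bar\rho_\alpha\rho'\\
&+f(1+a)(\bar f_1y'+\bar yf_1')+i\bar f_2(fg\rho')_\alpha-ifg\bar\rho_\alpha f_2'\Big\}.
\end{align*}
For $f=1$ and $f=\partial_lh$, each term has degree at least three. Each is tame by \eqref{diffd} and the duality of $H^{0,\frac12}$ and $H^{0,-\frac12}$. The same duality handles $\int\Im Y_\alpha|\rho|^2$, because $\rho_t\in H^{0,-\frac12}$.

We turn to the last part of $E_\nu$. Let $L_\nu'R$ be $L_\nu R$ without its term $\partial^\nu h\,R_\alpha$. By Lemmas \ref{l:prod} and \ref{l:table},
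\[
\|L_\nu Y\|_{H^{0,1}}+\|\partial_tL_\nu Y\|_{L^2}+\|L'_\nu R\|_{H^{0,\frac32}}+\|\partial_tL'_\nu R\|_{H^{0,\frac12}}\lesssim AB .
\]
These four functions are paired with $y_t\in H^{0,-1}$, $y\in L^2$, $\rho_{\alpha t}\in H^{0,-\frac32}$ and $\rho_\alpha\in H^{0,-\frac12}$ respectively, which gives tame forms.

For the omitted term we use \eqref{transport} with $\phi=\partial^\nu h\,R_\alpha\in H^{0,1}$. We have $D_t\rho\in L^2$. We also have $D_t\phi\in H^{0,\frac12}$, because $D_t\partial^\nu h$ consists of $\partial^\nu D_th$ and of terms $\partial^\beta b\,\partial^\gamma h_\alpha$ with $\beta\ne0$. So this contribution is tame as well.

\medskip
\emph{c) The growth bound.} Let $\mathcal T(h,Y,R)$ be the sum of the trilinear forms found in b). The forms of higher degree are $O(A^2B^2)$. By a), $\mathcal T(2\Re W,W_\alpha,R)=0$ for all holomorphic trigonometric polynomials $W$ and $R$, and hence for all smooth holomorphic $W$ and $R$. The difference $Y-W_\alpha=-YW_\alpha$ is $O(AB)$ in the high norm and $O(A^2)$ in the low norm. Since $\mathcal T$ is tame, it follows that $\mathcal T(h,Y,R)=O(A^2B^2)$. Thus $|\frac d{dt}E_\nu|\lesssim A^2B^2$.

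\medskip
\emph{d) Long waves and coercivity.} Let $\Pi=1_{[-1,0)}(D)$ and
\[
E=\|\Pi\tilde W\|_{H^s}^2+\|\Pi|D|^{\frac12}\tilde Q\|_{H^s}^2+\sum_{|\nu|\le s}E_\nu .
\]
By Lemmas \ref{l:prod} and \ref{l:table}, the right-hand sides in Lemma \ref{l:nf} are $O(A^2B)$ in $H^{s,-1}$. Since $\Pi$ maps this space to $H^s$, the first two terms of $E$ also satisfy the growth bound. The same lemmas give
\[
E=\|\Pi(W,|D|^{-\frac12}R)\|_{H^s}^2+\sum_{|\nu|\le s}\|\partial^\nu(W_\alpha,|D|^{\frac12}R)\|_{L^2}^2+O(AB^2)\approx B^2 .\qedhere
\]
\end{proof}

\section{Multiplicative bounds}\label{s:mult}

\begin{lemma}\label{l:prod}
Let $\sigma,\sigma_1,\sigma_2\in[-2,\frac32]$ and $|\beta|+|\gamma|\le s$.

\textup{(a)} If $\sigma\le\sigma_1+|\gamma|$ and $\sigma\le\sigma_2+|\beta|$, then
\[
\|\partial^\beta f\,\partial^\gamma f'\|_{H^{0,\sigma}}\lesssim\|f\|_{H^{s,\sigma_1}}\|f'\|_{[6]}+\|f\|_{[6]}\|f'\|_{H^{s,\sigma_2}} .
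\]

\textup{(b)} If $f,f'$ are holomorphic, then $P[\partial^\beta f\,\partial^\gamma\bar f']$ satisfies the same bound under the sole condition $\sigma\le\sigma_1+|\gamma|$.

\textup{(c)} $\|ff'\|_{H^{0,\sigma}}\lesssim\|f\|_{[2]}\|f'\|_{H^{0,\sigma}}$.
\end{lemma}

\begin{proof}
Let $j,j'$ be the input harmonics, and recall that $|\xi_j|\lesssim|j|$. We have $\la\xi_{j+j'}\ra^\sigma\lesssim\la\xi_j\ra^\sigma\la j'\ra^{2}$, which gives (c) by Young's inequality.

For (a), by symmetry we may assume $|j|\ge|j'|$. Put $\delta=(\sigma-\sigma_1)_+$, so that $\delta\le\min(|\gamma|,4)$. Then
\[
\la j\ra^{|\beta|}\la j'\ra^{|\gamma|}\la\xi_{j+j'}\ra^\sigma\lesssim\la j\ra^{|\beta|+\delta}\la\xi_j\ra^{\sigma_1}\la j'\ra^{|\gamma|+2}\le\la j\ra^s\la\xi_j\ra^{\sigma_1}\la j'\ra^{6},
\]
and Young's inequality applies again.

In (b) the region $|j|\ge|j'|$ is treated in the same way. The projection forces $|\xi_{j'}|,|\xi_{j+j'}|\le|\xi_j|$. So in the region $|j|<|j'|$ the weight is $\lesssim\la j\ra^4\la j'\ra^s\la\xi_{j'}\ra^{\sigma_2}$.
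\end{proof}

\begin{lemma}\label{l:table}
For a smooth solution with $A$ small, the following functions are $O(B)$ in $H^{s,\sigma}$:
\[
\begin{array}{c|c|c|c|c}
\sigma=1&\sigma=\frac12&\sigma=0&\sigma=-\frac12&\sigma=-1\\[2pt]\hline
W,\ h&R,\ a,\ b,\ D_th&Y,\ M,\ Q_\alpha,\ h_t&R_t&Y_t
\end{array}
\]
They and their first derivatives in $\theta$ are $O(A)$ in the norm $\|\cdot\|_{[7]}$. Moreover,
\begin{equation}\label{QR}
\|Y-W_\alpha\|_{H^s}+\big\||D|^{-\frac12}(Q_\alpha-R)\big\|_{H^s}\lesssim AB .
\end{equation}
\end{lemma}

\begin{proof}
The choice of $r$ gives $\|W\|_{[10]}+\|R\|_{[9]}\lesssim A$. The bounds for $Y$ follow by summing the series $Y=W_\alpha-W_\alpha^2+\cdots$, using Lemma \ref{l:prod}(a). Those for $a,b,M$ follow from Lemma \ref{l:prod}(b). The remaining entries follow from $Q_\alpha=R(1+W_\alpha)$ and \eqref{wwd}.

In the product $Q_\alpha-R=RW_\alpha$, the two input frequencies have the same sign, so the output frequency is at least as large as each of them. Hence the Fourier coefficients of $|D|^{-1/2}(RW_\alpha)$ are dominated by the convolution of the moduli of those of $R$ and $|D|^{1/2}W$. This gives \eqref{QR}.
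\end{proof}

\section{Global solutions for the focusing Schr\"odinger equation}\label{s:nls}

Here we prove Theorem \ref{t:nls}. The notation of this section is independent of the others. Equation \eqref{nls} is the compatibility condition of the Zakharov--Shabat pair $\psi_x=\mathsf U\psi$, $\psi_t=\mathsf V\psi$, where $\zeta\in\C$ and
\[
\mathsf U=\begin{pmatrix}-i\zeta&u\\-\bar u&i\zeta\end{pmatrix},\qquad
\mathsf V=\begin{pmatrix}-2i\zeta^2+i|u|^2&2\zeta u+iu_x\\-2\zeta\bar u+i\bar u_x&2i\zeta^2-i|u|^2\end{pmatrix}.
\]
The propagator of the time equation is entire in $\zeta$. It is unitary on the real axis, and its behavior for large nonreal $\zeta$ is dictated by the initial data. We shall bound it using only these two facts and the maximum principle.

\subsection{The Weyl function}
For $\varrho\ge2$ let $\Omega_\varrho=\{\zeta:|\zeta|\ge\varrho,\ |\Im\zeta|\ge|\zeta|^{-3}\}$. The ratio $w=\psi_2/\psi_1$ obeys the Riccati equation
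\begin{equation}\label{ric}
w_x=-\bar u+2i\zeta w-uw^2 .
\end{equation}
This equation is solved, up to an error $O(|\zeta|^{-7})$, by
\[
q=\sum_{l=1}^7\frac{q_l}{(2i\zeta)^l},\qquad q_1=\bar u,\qquad q_{l+1}=\partial_xq_l+u\sum_{l_1+l_2=l}q_{l_1}q_{l_2}.
\]

\begin{lemma}\label{l:weyl}
Let $u\in C_b^7(\R)$. There are $\varrho$ and $C$, depending only on $\|u\|_{C^7_b}$, such that for $\zeta\in\Omega_\varrho$ equation \eqref{ric} has a unique solution on $\R$ with $|w-q|\le C|\zeta|^{-4}$. It is continuous in $\zeta\in\Omega_\varrho$ and holomorphic in the interior.

If $u\in C([0,t_*];C^9_b)$ solves \eqref{nls} and $\varrho$ is chosen uniformly in $t$, then
\begin{equation}\label{rict}
w_t=\mathsf V_{21}+(\mathsf V_{22}-\mathsf V_{11})w-\mathsf V_{12}w^2 .
\end{equation}
\end{lemma}

\begin{proof}
The difference $v=w-q$ must solve
\[
v_x=(2i\zeta-2uq)v-uv^2+O(|\zeta|^{-7}).
\]
Multiply the approximate equation for $q$ by $\bar q$ and take real parts. This gives
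\[
\Re(2i\zeta-2uq)=-2\Im\zeta\,\frac{1-|q|^2}{1+|q|^2}+\partial_x\log(1+|q|^2)+O(|\zeta|^{-8}).
\]
So for large $\varrho$, the propagator of $\partial_x-(2i\zeta-2uq)$ from $x'$ to $x$ is at most $2e^{-|\Im\zeta||x-x'|}$ whenever $x-x'$ has the sign of $\Im\zeta$. This operator therefore has an inverse on $C_b(\R)$, of norm at most $2|\zeta|^3$. The contraction principle gives a solution $v=O(|\zeta|^{-4})$, which is unique in a ball of radius $c|\zeta|^{-3}$ and depends holomorphically on $\zeta$.

If $u$ solves \eqref{nls}, then $u\in C^1([0,t_*];C_b^7)$. By the implicit function theorem, $w$ is $C^1$ in $t$ with values in $C^1_b$. Let $z$ be the difference of the two sides of \eqref{rict}. The compatibility of the Lax pair gives $z_x=(2i\zeta-2uw)z$. Since $z$ is bounded and $|w-q|\ll|\zeta|^{-3}$, the invertibility above forces $z=0$.
\end{proof}

\subsection{The amplitude bound}
We prove Theorem \ref{t:nls}(a). By translation it suffices to estimate $u(t,0)$, for a fixed $t\in[0,t_*]$. The constants $C,c$, and those implicit in $\lesssim$, depend only on $\|u(0)\|_{C_b^7}$.

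Let $\Omega=\Omega_{\varrho_0}$ be the region given by Lemma \ref{l:weyl} for the initial data. Let $w_0(\zeta)$ and $q_0(\zeta)$ be the values of $w$ and $q$ at time zero and $x=0$. We may assume that $|w_0|\le\frac12$ on $\Omega$. Let $\Sigma$ be the closure of $\C\setminus\Omega$.

Let $\Phi(\zeta)$ be the propagator of $\psi_t=\mathsf V\psi$ from time $0$ to time $t$, at $x=0$. It is entire. The coefficients of the polynomial $\mathsf V(\zeta)$ lie in $\mathfrak{su}(2)$, which has three consequences:
\begin{enumerate}
\item[(i)] $\|\Phi(\zeta)\|=1$ for real $\zeta$;
\item[(ii)] $\Phi(\zeta)\mathsf J=\mathsf J\,\overline{\Phi(\bar\zeta)}$, where $\mathsf J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$;
\item[(iii)] $\Phi$ is bounded on $\Sigma$, because the Hermitian part of $\mathsf V$ is $O(|\Im\zeta|(|\zeta|+|u|))$.
\end{enumerate}
The bound in (iii) depends on the solution, and we use it only qualitatively. On $\Omega$ define the vector
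\[
n(\zeta)=e^{2i\zeta^2t}\,\Phi(\zeta)\binom1{w_0(\zeta)} .
\]

\emph{Step 1: the behavior at infinity.} Let $\zeta\in\Omega$ be large, depending on the solution. Then \eqref{rict} applies and gives
\[
n(\zeta)=\binom1{w(t,0,\zeta)}\exp\int_0^t\big(i|u|^2+(2\zeta u+iu_x)w\big)(t',0)\,dt' .
\]
Since $w=\bar u/(2i\zeta)+O(|\zeta|^{-2})$, the integrand is $O(|\zeta|^{-1})$. Hence $n$ is bounded on $\Omega$, and
\begin{equation}\label{recover}
2i\zeta\,n_2(\zeta)\to\overline{u(t,0)}\qquad\text{as }\zeta\to\infty\text{ in }\Omega .
\end{equation}

\emph{Step 2: a bound in terms of the data.} Put $\phi(\zeta)=4t|\Re\zeta\,\Im\zeta|$. The vectors $(1,w_0(\zeta))^{\mathsf T}$ and $\mathsf J(1,\overline{w_0(\bar\zeta)})^{\mathsf T}$ form a basis of $\C^2$, with uniform bounds. By (ii), for $\zeta\in\Omega$,
\begin{equation}\label{compare}
|n(\zeta)|\le Ce^{\phi}\|\Phi(\zeta)\|,\qquad \|\Phi(\zeta)\|\le Ce^\phi\max\big(|n(\zeta)|,|n(\bar\zeta)|\big).
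\end{equation}
Consider the weight
\[
H(\zeta)=1+t\,\frac{1+|\Im\zeta|}{(\Re\zeta)^2+(1+|\Im\zeta|)^2},
\]
which is harmonic in the upper and lower half-planes. We have $1+\phi\lesssim H$ wherever $|\Im\zeta|\lesssim\la\zeta\ra^{-3}$, and in particular on $\Sigma$. Set
\[
\kappa=\sup_\Sigma\frac{\log\|\Phi\|}{H},
\]
which is nonnegative by (i) and finite by (iii). We claim that $\kappa\le C$.

By \eqref{compare}, $\log|n|\le(\kappa+C)H$ on $\partial\Omega$. The function $\log|n|$ is subharmonic and bounded above. The Phragm\'en--Lindel\"of principle, applied in each half-plane, gives
\begin{equation}\label{nbound}
\log|n|\le(\kappa+C)H\quad\text{in }\Omega .
\end{equation}
We now use the second bound in \eqref{compare} on $\Omega$, and the definition of $\kappa$ on $\Sigma$. With a larger $C$, we obtain
\begin{equation}\label{Phibound}
\log\|\Phi\|\le(\kappa+C)H\quad\text{wherever }|\Im\zeta|\lesssim\la\zeta\ra^{-3}.
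\end{equation}

Take a nonreal $\zeta_0\in\Sigma$. Consider the half-disc containing $\zeta_0$, with center $\Re\zeta_0$, radius $2|\Im\zeta_0|$, and diameter on the real axis. Its radius is at most $2\varrho_0$. So \eqref{Phibound} holds on it, and $H\ge cH(\zeta_0)$ there. The subharmonic function $\log\|\Phi\|-(\kappa+C)H$ is thus nonpositive on the half-disc. By (i), it is at most $-c(\kappa+C)H(\zeta_0)$ on the diameter. The harmonic measure of the diameter at $\zeta_0$ is an absolute constant. Hence, with a smaller $c\in(0,1)$,
\[
\log\|\Phi(\zeta_0)\|\le(1-c)(\kappa+C)H(\zeta_0).
\]
Taking the supremum over $\zeta_0$ gives $\kappa\le(1-c)(\kappa+C)$, and the claim follows.

\emph{Step 3: recovering the solution.} Let $\varrho=\varrho_0+t$. For $|\zeta|\ge\varrho$ we have $H\le2$. In this region, \eqref{nbound} gives $|n|\le C$ on $\Omega$, and \eqref{Phibound} gives $e^\phi\|\Phi\|\le C$ in the layer $|\Im\zeta|\le3|\zeta|^{-3}$.

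Choose a smooth $\chi$ with $\chi=0$ on $[0,2]$ and $\chi=1$ on $[3,\infty)$. For $|\zeta|>\varrho$, let $f(\zeta)$ be the second component of
\[
e^{2i\zeta^2t}\,\Phi(\zeta)\binom{1}{q_0+\chi(|\zeta|^3|\Im\zeta|)(w_0-q_0)} .
\]
Then $|f|\le C$, and $f=n_2$ outside the layer. Since $q_0$ is holomorphic across the real axis, $\bar\partial f$ comes only from the cutoff. It is supported in the layer, where it is $O(|\zeta|^3|\zeta|^{-4})$. Extended by zero, it is therefore bounded by $C$ in $L^1\cap L^\infty(\C)$.

Let $f_0$ be the Cauchy transform of $\bar\partial f$. Then $|f_0|\le C$ everywhere, and $|f_0(i\eta)|\le C/\eta$ for large $\eta>0$. The difference $f-f_0$ is holomorphic and bounded by $C$ on $|\zeta|>\varrho$. It vanishes at infinity, by \eqref{recover}. The Schwarz lemma gives $|f-f_0|\le C\varrho/|\zeta|$. Letting $\zeta\to i\infty$ in \eqref{recover}, we conclude that $|u(t,0)|\le C\varrho\lesssim1+t$. \qed

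\subsection{Quasiperiodic data}
We prove Theorem \ref{t:nls}(b). The linear group of \eqref{nlsom} is unitary on the algebra $H^m(\T^d)$, so the equation is locally well-posed there. The Moser product estimate gives, for $\tau\ge0$,
\begin{equation}\label{moser}
\|u(\tau)\|_{H^m}\le\|u(0)\|_{H^m}\exp\Big(C_{m,d}\,|\om|^5\int_0^\tau\|u\|_{L^\infty}^2\Big).
\end{equation}
Restrict $u$ to any line $\theta+\lambda X$, and set $t=\om^5\tau/4$ and $x=\sqrt2\,\om^4X$. This gives a $C^9_b$ solution of \eqref{nls}, whose data are bounded in $C^7_b$ independently of $\theta$. Part (a), which holds in both time directions by complex conjugation, shows that $\|u(\tau)\|_{L^\infty}$ grows at most linearly. By \eqref{moser} the solution is global. \qed

\section{The limiting dynamics}\label{s:lim}

Let $\e_n\to0$, let $k_n$ be admissible, and consider smooth solutions with $B(0)=O(\e_n)$. A superscript $n$ indicates dependence on $k_n$. Define the slow time $\tau$ and the profiles $c^n$ by
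\[
\tau=\e_n^2t,\qquad w_\bj(t)=\e_n\,e^{i\om_\bj^nt}\,c^n_\bj(\tau).
\]
We set $c^n_\bj=0$ if $\xi_j^n\le0$, and we define $\tilde c^n$ from $\tilde w$ in the same way. By a diagonal argument, we pass to a subsequence along which:
\begin{itemize}
\item $k_n$ converges, and each $\xi^n_j$ eventually has a fixed sign;
\item each ratio $\xi^n_j/\e_n$ has a limit in $[-\infty,\infty]$;
\item for each interaction in \eqref{modes}, $\Delta^n_i/\e_n^2$ has a limit $\Lambda\in[-\infty,\infty]$;
\item $c^n(0)$ converges in $\ell^2_r$ to some $c^0\in\ell^2_s$.
\end{itemize}
From now on, modes are those with $\xi_j^n>0$ for large $n$, and $\om_\bj=\lim\om^n_\bj$.

\begin{lemma}\label{l:compact}
Suppose that $B=O(\e_n)$ uniformly for $0\le\tau\le\tau_n$, where $\tau_n\le T$. Extend $c^n$ to $[0,T]$ by its value at $\tau_n$. Along a further subsequence, $\tau_n\to\tau_*$ and $c^n\to c$ in $C([0,T];\ell^2_r)$. On $[0,\tau_*]$ the limit solves
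\begin{equation}\label{limit}
\partial_\tau c_\bj=\frac i2\sum_{\substack{j_1+j_2-j_3=j\\|\Lambda|<\infty}}m(\om_\bj,\om_{\bj_3})\,e^{i\Lambda\tau}c_{\bj_1}c_{\bj_2}\bar c_{\bj_3},\qquad c(0)=c^0 .
\end{equation}
\end{lemma}

\begin{proof}
The profiles are bounded in $\ell^2_s$. By \eqref{modes}, each $\tilde c^n_\bj=c^n_\bj+O(\e_n)$ is uniformly Lipschitz in $\tau$. The Arzel\`a--Ascoli theorem gives the convergence.

Now integrate \eqref{modes} in $\tau$. The remainder contributes $O(\e_n)$. The cubic sums have uniformly small tails, so we may pass to the limit term by term. Terms with $|\Lambda|=\infty$ disappear, by the Riemann--Lebesgue lemma. For all other terms $\Delta_i^n\to0$, and \eqref{null} and \eqref{m} give \eqref{limit}.
\end{proof}

To solve \eqref{limit}, we sort the modes into wave trains. The set
\[
\Gamma=\{l\in\Z^d:\ \xi^n_l=O(\e_n)\}
\]
is a subgroup, on which $l\mapsto\lim\xi^n_l/\e_n$ is additive. We write this map as $l\mapsto\la\lambda,l\ra$ with $\lambda\in\R^d$, and denote its kernel in $\Gamma$ by $\Gamma_0$.

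Two modes with nonzero limiting frequency are \emph{equivalent} if they have the same sign and their harmonics differ by an element of $\Gamma$. All modes in a class $\fc$ have the same limiting frequency $\om_\fc$. Choose a harmonic $j_\fc$ of minimal length in the class, let $\om^n_\fc$ be its frequency, and write $c_{\fc,l}$ for the profile of the mode in $\fc$ with harmonic $j_\fc+l$. The envelope of the class is
\[
\Psi_\fc(\tau,\theta)=\sum_{l\in\Gamma}c_{\fc,l}(\tau)\exp\Big(-\frac{i\tau\la\lambda,l\ra^2}{8\om_\fc^3}-i\la l,\theta\ra\Big).
\]
Minimality gives $|j_\fc|\le|j_\fc+l|$ and $|l|\le2|j_\fc+l|$. Since $s\ge2r$, it follows that
\begin{equation}\label{summable}
\sum_\fc\la j_\fc\ra^{2r}\|\Psi_\fc(0)\|_{H^r}^2\lesssim\|c^0\|_{\ell^2_s}^2 .
\end{equation}

\begin{lemma}\label{l:solve}
Let $c\in C([0,\tau_*];\ell^2_r)$ solve \eqref{limit}, with $\tau_*\le T$. Then the profiles with $\om_\bj=0$ are constant, and
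\[
\Psi_\fc=e^{i\varphi_\fc}u_\fc .
\]
Here $u_\fc$ is the global solution of \eqref{nlsom} with $\om=\om_\fc$ and data $\Psi_\fc(0)$. The phase $\varphi_\fc$ is real, satisfies $\partial_X\varphi_\fc=0$, and is determined by $c^0$.

In particular $c$ is unique. Moreover $\|c(\tau)\|_{\ell^2_r}\le C_*$, where $C_*$ depends only on $T$ and on the limits fixed at the beginning of this section.
\end{lemma}

\begin{proof}
Since $m(\om,\om')=0$ when $\om\om'=0$, the modes of limiting frequency zero are constant and do not act on the others.

\medskip
\emph{a) The surviving interactions.} Consider a nonzero term of \eqref{limit}. By Lemma \ref{l:sym}, after possibly exchanging $\bj_1$ and $\bj_2$, its limiting frequencies satisfy $\om_1=\om\neq0$ and $\om_2=\om_3\ne0$. Put $l=j-j_1=j_2-j_3$ and $l'=j-j_2$. Taylor's formula for the square root gives
\begin{align*}
\Delta^n_2&=\xi^n_l\Big(\frac1{2\om_3}-\frac1{2\om}+o(1)\Big)&&\text{if }\om_3\ne\om,\\
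\Delta^n_2&=\xi_l^n\,\xi^n_{l'}\Big(\frac1{4\om^3}+o(1)\Big)&&\text{if }\om_3=\om .
\end{align*}
Recall that $\Delta^n_2=O(\e_n^2)$. In the first case it follows that $l\in\Gamma_0$. In the second case, if one of $l,l'$ lies outside $\Gamma$, then the other lies in $\Gamma_0$. So only two kinds of terms survive.

In terms of the first kind, all four modes lie in one class $\fc$. Every such term occurs, with $\Lambda=\la\lambda,l\ra\la\lambda,l'\ra/(4\om_\fc^3)$ and $m=\om_\fc^5$.

In terms of the second kind, up to the exchange of $\bj_1$ and $\bj_2$, we have $\bj,\bj_1\in\fc$ and $\bj_2,\bj_3\in\fc'\ne\fc$, with $l\in\Gamma_0$. Then
\[
\Delta_2^n=\xi^n_l\Big(\frac1{2\om^n_{\fc'}}-\frac1{2\om^n_\fc}\Big)+O(\e_n|\xi^n_l|),
\]
and the error is $o(\e_n^2)$. Thus $\Lambda=\Lambda_{\fc\fc'}(l)$ depends only on the two classes and on $l$, and it is odd in $l$.

\medskip
\emph{b) The envelope equations.} Write $|\Psi_{\fc'}|^2=\sum_l\mu_{\fc'}(l)e^{-i\la l,\theta\ra}$. By a), equation \eqref{limit} becomes
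\[
i\partial_\tau\Psi_\fc+\frac1{8\om_\fc^3}\partial_X^2\Psi_\fc+\frac{\om_\fc^5}2|\Psi_\fc|^2\Psi_\fc+V_\fc\Psi_\fc=0,
\]
where
\begin{equation}\label{V}
V_\fc=\sum_{\fc'\ne\fc}m(\om_\fc,\om_{\fc'})\sum_{\substack{l\in\Gamma_0\\|\Lambda_{\fc\fc'}(l)|<\infty}}\mu_{\fc'}(l)\,e^{i\Lambda_{\fc\fc'}(l)\tau-i\la l,\theta\ra},\qquad \varphi_\fc:=\int_0^\tau V_\fc .
\end{equation}
The potential $V_\fc$ is real, and $\partial_XV_\fc=0$. Because it is real, $\partial_\tau|\Psi_\fc|^2$ is an $X$ derivative. Hence $\mu_\fc(l)$ is constant in time for $l\in\Gamma_0$, and so every $V_\fc$ is determined by $c^0$. The function $e^{-i\varphi_\fc}\Psi_\fc$ solves \eqref{nlsom}. It therefore coincides with the global solution $u_\fc$ given by Theorem \ref{t:nls}(b).

\medskip
\emph{c) The bound.} In this step constants may depend on $T$ and on the fixed limits. We have $\om_\fc^2\lesssim|j_\fc|$. By \eqref{summable}, the quantity $T|\om_\fc|^5\|\Psi_\fc(0)\|_{H^r}^2$ is small for all but finitely many classes. For those classes, \eqref{moser} gives $\|u_\fc\|_{H^r}\le2\|\Psi_\fc(0)\|_{H^r}$ on $[0,T]$. The finitely many remaining $u_\fc$ are global. Thus $\|u_\fc\|_{H^r}\lesssim\|\Psi_\fc(0)\|_{H^r}$ on $[0,T]$, uniformly in $\fc$.

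Next, $|m(\om_\fc,\om_{\fc'})|\lesssim|j_\fc||j_{\fc'}|^{3/2}$. So \eqref{V} and \eqref{summable} give $\|\varphi_\fc\|_{H^r}\lesssim\la j_\fc\ra$. Since $\varphi_\fc$ is real, $\|e^{i\varphi_\fc}\|_{H^r}\lesssim\la j_\fc\ra^r$. We conclude that
\begin{align*}
\|c(\tau)\|_{\ell^2_r}^2&\lesssim\|c^0\|_{\ell_r^2}^2+\sum_\fc\Big(\la j_\fc\ra^{2r}\|\Psi_\fc(\tau)\|_{L^2}^2+\|\Psi_\fc(\tau)\|_{H^r}^2\Big)\\
&\lesssim\|c^0\|_{\ell_r^2}^2+\sum_\fc\la j_\fc\ra^{2r}\|\Psi_\fc(0)\|_{H^r}^2,
\end{align*}
which is finite by \eqref{summable}.
\end{proof}

\section{Long time existence}\label{s:end}

We treat smooth solutions first, and pass to general data in Section \ref{ss:rough}.

\subsection{Arbitrary wave numbers}
Take a sequence as in Section \ref{s:lim}, with the subsequence fixed there. Fix $T$, and let $C_*$ be the constant in Lemma \ref{l:solve}. Let $\tau_n\le T$ be maximal such that the $n$-th solution exists and satisfies $\|c^n\|_{\ell^2_r}\le C_*+1$ on $[0,\tau_n)$. On this interval $A\le\sqrt2(C_*+1)\e_n$, so Theorem \ref{t:ee} gives
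\begin{equation}\label{Bbound}
B\lesssim\e_n\exp\big(C(C_*+1)^2T\big).
\end{equation}
For large $n$ the solution therefore continues past $\tau_n$. Hence either $\tau_n=T$, or $\|c^n(\tau_n)\|_{\ell^2_r}=C_*+1$.

Suppose the second alternative occurs infinitely often. Then Lemma \ref{l:compact} produces a solution of \eqref{limit} with $\|c(\tau_*)\|_{\ell^2_r}=C_*+1$, which contradicts Lemma \ref{l:solve}. So $\tau_n=T$ for large $n$, and \eqref{Bbound} holds for $0\le t\le T\e_n^{-2}$.

\begin{proof}[Proof of Theorem \ref{t:life}(a)]
Suppose the statement fails for some $T$. Then there are $\e_n\to0$, admissible $k_n$, and data of size at most $\e_n$, for which the solution breaks down or $B$ exceeds $n\e_n$ by the time $T\e_n^{-2}$. We have just excluded this along a subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dyn}]
The solution of \eqref{limit} is unique. Hence $c^n\to c$ in $C([0,T];\ell^2_r)$ for every $T$, along the whole subsequence fixed in Section \ref{s:lim}. For the mode $\bj\in\fc$ with harmonic $j_\fc+l$, we have
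\[
\om_\bj^n=\om^n_\fc+\frac{\xi_l^n}{2\om^n_\fc}-\e_n^2\frac{\la\lambda,l\ra^2}{8\om_\fc^3}+o(\e_n^2).
\]
Insert this into $W_n=\e_n\sum c^n_\bj e^{i\om^n_\bj t-i\la j,\theta\ra}$ and use Lemma \ref{l:solve}. This proves the expansion for each Fourier coefficient. The tails of $c^n$ and $c$ in $\ell^2_r$ are uniformly small, so the expansion holds in $H^r$.
\end{proof}

\subsection{Diophantine wave numbers}
\begin{proof}[Proof of Theorem \ref{t:life}(b)]
We choose $0<\delta\ll\eta\ll1$, depending on $d,s,\mu$. The exponents $C$ below do not depend on $\delta$ or $\eta$. Make the bootstrap assumption $A\le2\e$ on an interval $0\le\tau\le\tau_*$, where $\tau=\e^2t$ and $\tau_*\le c\log(1/\e)$. If $c$ is small, Theorem \ref{t:ee} gives $B\lesssim\e^{1-\delta}$. The modes with $|j|>\e^{-2\delta}$ then contribute $O(\e^{1+\delta})$ to $A$.

Fix a mode with $|j|\le\e^{-2\delta}$, and compute $\partial_\tau|\tilde c_\bj|^2$ from \eqref{modes}. We discard the quartic remainder and the terms with an input $|j_i|>\e^{-\eta}$. In the other terms we replace $c$ by $\tilde c$. The total error is $O(\e^{-C\delta}(\e^\eta+\e^{1-C\eta}))$.

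Terms of the second type with $\{\bj_1,\bj_2\}=\{\bj,\bj_3\}$ do not contribute, because $N_2$ is imaginary. We claim that all remaining terms satisfy
\[
|N_i|\lesssim\e^{-C\eta}|\Delta_i| .
\]
For $i=1,3$ this is \eqref{null}. For $i=2$, the Diophantine condition shows that distinct modes in our range have frequencies separated by $\gtrsim\e^{C\eta}$. If $\bj_3\notin\{\bj_1,\bj_2\}$, then \eqref{factor} gives $|\Delta_2|\gtrsim\e^{C\eta}$. Otherwise $\Delta_2$ is itself the difference of the frequencies of two distinct modes. This proves the claim.

We now integrate these terms by parts in $\tau$, using the oscillating factor $e^{i\Delta_i\tau/\e^2}$ and the bound $|\partial_\tau\tilde c|\lesssim\e^{-C\delta}$. Altogether,
\[
\big||c_\bj(\tau)|^2-|c_\bj(0)|^2\big|\lesssim\e^{-C\delta}\big(\e^\eta+\e^{1-C\eta}\big)\log(1/\e).
\]
Summing with the weights $\la j\ra^{2r}$ over $|j|\le\e^{-2\delta}$ costs another factor $\e^{-C\delta}$. By the choice of $\delta$ and $\eta$, we obtain $A^2\le\e^2+o(\e^2)$. This closes the bootstrap.
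\end{proof}

\subsection{General data as limits of smooth data}\label{ss:rough}
Fix $k$, and truncate the Fourier series of the data $(W,R)$. This does not increase the $\X^s$ norm, and it makes $Q$ a trigonometric polynomial. The resulting smooth solutions obey the bounds of Theorem \ref{t:life} on a common time interval.

By the difference bound of \cite{IWZ}, these solutions converge in $\mathcal H^0$, uniformly on that interval. The limit inherits the bounds by Fatou's lemma. It agrees with the local solution for the given data, which therefore extends to the whole interval.

Each Fourier coefficient converges uniformly in time, and $B$ is bounded. So the convergence also holds in the norm defining $A$. In Theorem \ref{t:dyn} we may thus replace the $n$-th solution by a smooth one within distance $\e_n^2$ of it on $[0,T_n\e_n^{-2}]$, where $T_n\to\infty$ slowly. This completes the proofs of Theorems \ref{t:life} and \ref{t:dyn}.

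\subsection{A single wave train}
\begin{proof}[Proof of Corollary \ref{c:one}]
Here $\Gamma=\{0\}\times\Z^{d-1}$, and $c^0$ is supported in the class of the mode $((1,0,\dots,0),+)$. The phase of this class vanishes, by \eqref{V}. The limit does not depend on the subsequence, so the expansion follows from Theorem \ref{t:dyn} and the embedding $H^r\subset L^\infty$.

For the lower bound on $C(T)$ we use the Akhmediev breather \cite{AK},
\[
u^*(\tau,X)=e^{i\tau/2}\,\frac{\cos2X+i\sqrt2\sinh(\tau/2)}{\cos2X-\sqrt2\cosh(\tau/2)},
\]
which solves \eqref{nlsom} on the line with $\om=1$. Let $N$ be the integer part of $e^{T/(2s+2)}$, and take
\[
\lambda=(2/N,0,\dots,0),\qquad u(\tau,\theta)=u^*(\tau-T,N\theta_2/2).
\]
Then $\|u(0)\|_{H^{s+1}}\lesssim1+N^{s+1}e^{-T/2}\lesssim1$, whereas $\|u(T)\|_{H^r}\gtrsim N^r$. For small $\e$, the corresponding water waves have $B(0)\lesssim\e$ and $B(T\e^{-2})\gtrsim N^r\e$, with constants independent of $T$. Hence $C(T)\ge ce^{cT}$.
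\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} N.~N. Akhmediev and V.~I. Korneev. Modulation instability and periodic solutions of the nonlinear Schr\"odinger equation. \emph{Theoret. and Math. Phys.}, 69, 1986.

\bibitem{ABZ} T. Alazard, N. Burq, and C. Zuily. Cauchy theory for the gravity water waves system with non-localized initial data. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 33, 2016.

\bibitem{BFP} M. Berti, R. Feola, and F. Pusateri. Birkhoff normal form and long time existence for periodic gravity water waves. \emph{Comm. Pure Appl. Math.}, 76, 2023.

\bibitem{BM} D. Bilman and P.~D. Miller. A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation. \emph{Comm. Pure Appl. Math.}, 72, 2019.

\bibitem{BE} A. Boutet de Monvel and I. Egorova. On solutions of nonlinear Schr\"odinger equations with Cantor-type spectrum. \emph{J. Anal. Math.}, 72, 1997.

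\bibitem{CS} G. Chen and Q. Su. Nonlinear modulational instability of the Stokes waves in 2d full water waves. arXiv:2012.15071.

\bibitem{CW} W. Craig and P.~A. Worfolk. An integrable normal form for water waves in infinite depth. \emph{Phys. D}, 84, 1995.

\bibitem{DG} D. Damanik and M. Goldstein. On the existence and uniqueness of global solutions for the KdV equation with quasi-periodic initial data. \emph{J. Amer. Math. Soc.}, 29, 2016.

\bibitem{DLX} D. Damanik, Y. Li, and F. Xu. Existence, uniqueness and asymptotic dynamics of nonlinear Schr\"odinger equations with quasi-periodic initial data: I. The standard NLS. Preprint, 2024.

\bibitem{DIP} Y. Deng, A.~D. Ionescu, and F. Pusateri. On the wave turbulence theory of 2D gravity waves, I: deterministic energy estimates; II: propagation of randomness. Preprints, 2022 and 2025.

\bibitem{DSS} B. Dodson, A. Soffer, and T. Spencer. The nonlinear Schr\"odinger equation on $\Z$ and $\R$ with bounded initial data: examples and conjectures. \emph{J. Stat. Phys.}, 180, 2020.

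\bibitem{DZ} A.~I. Dyachenko and V.~E. Zakharov. Is free-surface hydrodynamics an integrable system? \emph{Phys. Lett. A}, 190, 1994.

\bibitem{HIT} J.~K. Hunter, M. Ifrim, and D. Tataru. Two dimensional water waves in holomorphic coordinates. \emph{Comm. Math. Phys.}, 346, 2016.

\bibitem{IT} M. Ifrim and D. Tataru. The NLS approximation for two dimensional deep gravity waves. \emph{Sci. China Math.}, 62, 2019.

\bibitem{IWZ} M. Ifrim, J. Wilkening, and X. Zhao. Local well-posedness of spatially quasiperiodic gravity water waves in two dimensions. arXiv:2603.23908, 2026.

\bibitem{Ko} S. Kotani. Construction of KdV flow: a unified approach. \emph{Peking Math. J.}, 6, 2023.

\bibitem{LP} M.~S. Longuet-Higgins and O.~M. Phillips. Phase velocity effects in tertiary wave interactions. \emph{J. Fluid Mech.}, 12, 1962.

\bibitem{Oh1} T. Oh. On nonlinear Schr\"odinger equations with almost periodic initial data. \emph{SIAM J. Math. Anal.}, 47, 2015.

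\bibitem{Oh2} T. Oh. Global existence for the defocusing nonlinear Schr\"odinger equations with limit periodic initial data. \emph{Commun. Pure Appl. Anal.}, 14, 2015.

\bibitem{QPT} Spatially quasiperiodic gravity--capillary travelling waves in infinite depth. Preprint, arXiv:2612.10925, 2026.

\bibitem{Su} Q. Su. Partial justification of the Peregrine soliton from the 2D full water waves. \emph{Arch. Ration. Mech. Anal.}, 237, 2020.

\bibitem{TW} N. Totz and S. Wu. A rigorous justification of the modulation approximation to the 2D full water wave problem. \emph{Comm. Math. Phys.}, 310, 2012.

\bibitem{WZ} J. Wilkening and X. Zhao. Spatially quasi-periodic water waves of infinite depth. \emph{J. Nonlinear Sci.}, 31, 2021.

\bibitem{Wu09} S. Wu. Almost global wellposedness of the 2-D full water wave problem. \emph{Invent. Math.}, 177, 2009.

\bibitem{Wu20} S. Wu. The quartic integrability and long time existence of steep water waves in 2D. Preprint, 2020.

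\bibitem{Zh} X. Zhou. The Riemann--Hilbert problem and inverse scattering. \emph{SIAM J. Math. Anal.}, 20, 1989.

\end{thebibliography}

\end{document}
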